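\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
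\newcommand{\suq}{\subseteq}

\begin{document}
\title{Bi-Algebraic and Weil-Petersson Totally Geodesic Subvarieties of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Moonen and Ullmo-Yafaev, a subvariety of a Shimura variety is totally geodesic exactly when its lift to the symmetric domain is algebraic. I prove the corresponding statement for the moduli space $\MM_g$ of closed Riemann surfaces. A subvariety of positive dimension is totally geodesic for the Weil-Petersson metric if and only if its lift to Teichm\"uller space is real algebraic in the traces of the uniformizing Fuchsian group. Both properties turn out to be equivalent to invariance under a single earthquake flow. The main step compares an exponentially small error at a cusp of the subvariety with a function that is holomorphic across the boundary of a Bers slice.
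\end{abstract}

\section{Introduction}
Let $\pi:\mathcal{D}\to\Gamma\backslash\mathcal{D}$ be the uniformization of a connected Shimura variety. The map $\pi$ is transcendental, but its source and target each carry an algebraic structure. A subvariety is called \emph{bi-algebraic} if the components of its preimage are algebraic as well. These subvarieties are the ones that appear in Ax-Lindemann theorems, and they have a description in terms of differential geometry \cite{Mo,UY}.

\begin{theorem}[Moonen/Ullmo-Yafaev]\label{thm:classical}
An irreducible subvariety of a Shimura variety is bi-algebraic if and only if it is totally geodesic, if and only if it is weakly special.
\end{theorem}

Here we ask the same question about the moduli space $\MM_g$, $g\geq2$, and its uniformization by Teichm\"uller space $\TT$. A point of $\TT$ is a Fuchsian group, and the traces $2\cosh(\ell_\gamma/2)$ of its elements make $\TT$ a real semialgebraic set. The lengths $\ell_\gamma$ are real analytic, but they are not holomorphic.

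\begin{definition}\label{def:bialg}
Let $V\suq\MM_g$ be an irreducible closed algebraic subvariety of dimension $d\geq1$, and let $N$ be a \emph{lift} of $V$, that is, an irreducible component of its preimage in $\TT$. We call $V$:
\begin{itemize}
\item \emph{bi-algebraic} if the trace functions on $N$ generate a field of transcendence degree $2d$ over $\RR$, which is the least possible;
\item \emph{totally geodesic} if the smooth locus of $N$ has zero second fundamental form for the Weil-Petersson metric;
\item \emph{special} if $N$ is preserved by the earthquake flow of some nonzero measured lamination.
\end{itemize}
\end{definition}

Exponentiated Fenchel-Nielsen coordinates give the same notion of bi-algebraicity. The basic examples of all three properties are the loci of covers of a hyperbolic orbifold of fixed type, such as the hyperelliptic locus. Our main result is the following.

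\bigskip\noindent
\textbf{Theorem \ref{thm:main}.} \emph{An irreducible subvariety of $\MM_g$ of positive dimension is bi-algebraic if and only if it is totally geodesic, if and only if it is special.}

\bigskip
Bi-algebraicity in hyperbolic coordinates is put forward as the analogue of weak speciality in the recent preprint \cite[Section 1.12]{P1}. There it is the subject of Conjecture 1.12.1, and it is discussed alongside the Weil-Petersson metric. That paper allows marked points, which I do not treat. Explicit families in Fenchel-Nielsen coordinates were studied earlier by Leli\`evre and Silhol \cite{LS}.

On the metric side, Serv\'an \cite{Se} proved that Weil-Petersson totally geodesic subvarieties are locally rigid. Hu and Zuo \cite{HZ} proved that there are finitely many of dimension one, and finiteness in higher dimension is the subject of \cite{P2}. For the Teichm\"uller metric, in dimension at least two, there are Wright's finiteness theorem \cite{Wr20} and the classification of Apisa and Jia \cite{AJ}. To my knowledge, neither implication between bi-algebraicity and Weil-Petersson total geodesy has appeared before.

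The hardest part of \ref{thm:main} is to produce polynomial relations among traces from a hypothesis on curvature. This goes through the next statement.

\bigskip\noindent
\textbf{Theorem \ref{thm:key}.} \emph{Every totally geodesic subvariety of $\MM_g$ is special.}

\bigskip
A cusp of $V$ determines a function $\sum a_j\ell_{\alpha_j}^2$, and we show that its derivative normal to $N$ is exponentially small near the cusp. For a real analytic function this alone proves nothing. We therefore extend the lengths to quasi-Fuchsian groups, so that a Riemann surface and its conjugate vary independently. The normal derivative then becomes a holomorphic function on a linear slice of a Bers embedding, and it continues across the cusp. Such a function cannot decay that quickly unless it vanishes.

Section \ref{sect:background} collects the facts we need about lengths and projective structures. Section \ref{sect:special} shows that special subvarieties have the other two properties. Section \ref{sect:geodesic} proves \ref{thm:key}, and Section \ref{sect:bialg} completes the proof of \ref{thm:main}.

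\section{Length Functions and Projective Structures}\label{sect:background}
\subsection{Lifts}
We keep $V$, $N$ and $d$ as in \ref{def:bialg}, and write $G$ for the stabiliser of $N$ in the mapping class group. The translates of $N$ form a locally finite family, so $N/G$ is compact if $V$ is. The smooth locus $N_\reg$ is connected. Let $N^\circ$ be the dense open subset of $N_\reg$ consisting of points which lie on no other translate.

Lifting holonomy to $\operatorname{SL}_2$ identifies $\TT$ with a component of the real points of the $\operatorname{SL}_2(\CC)$ character variety $\mathcal{X}$. The Zariski closure $W\suq\mathcal{X}$ of $N$ is irreducible, and $V$ is bi-algebraic exactly when $\dim W=2d$.

\begin{lemma}\label{lma:flow}
If a real analytic vector field $\xi$ on $\TT$ is tangent to $N$ on a nonempty open subset of $N_\reg$, then its local flow preserves $N$.
\end{lemma}
\begin{proof}
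By continuation, $\xi$ is tangent to all of $N_\reg$. If $f$ is a local equation for $N$, then every $\xi^kf$ vanishes on $N_\reg$, hence on $N$. Now expand $f$ along a flow line.
\end{proof}

\begin{lemma}\label{lma:top}
Let $A$ be a complex analytic set of pure dimension $m$. A closed subset $F\suq A$ which is a topological $2m$-manifold is a union of irreducible components of $A$.
\end{lemma}
\begin{proof}
By invariance of domain, $F\cap A_\reg$ is open and closed in $A_\reg$. It is dense in $F$, because the singular locus has smaller dimension.
\end{proof}

\subsection{Earthquakes and Grafting}
The cotangent space at $X\in\TT$ is the space $Q(X)$ of holomorphic quadratic differentials, with norm $\|q\|=\int|q|$. The dual norm gives the Teichm\"uller metric, which equals the Kobayashi metric. Write $\ML$ for the space of measured laminations, and $q_X:\ML\to Q(X)$ for the Hubbard-Masur homeomorphism. Thus $q_X(\lambda)$ has horizontal foliation $\lambda$, and its norm is the extremal length $\Ext_\lambda(X)$. See \cite{Ga} for this material.

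Let $\PP$ be the space of marked projective structures. We identify its fibre over $X$ with $Q(X)$, taking the Fuchsian structure as origin. The holonomy map $\hol:\PP\to\mathcal{X}$ is a local biholomorphism. We write $\tw$ for earthquakes, $\Gr$ for projective grafting and $\gr$ for conformal grafting; see \cite{Du09}. We will use the following results.

\begin{itemize}
\item[(F1)] The length $\ell_\lambda$ is real analytic on $\TT$, and it depends continuously on $\lambda$ together with its derivatives. Its Weil-Petersson Hamiltonian flow is $\tw_{t\lambda}$. For fixed $X$, the map $\lambda\mapsto\tw_\lambda X$ is a homeomorphism $\ML\to\TT$, and $\lambda\mapsto d\ell_\lambda(X)$ is injective \cite{Ke83,Ke85,Wo10}.
\item[(F2)] The map $\Gr:\ML\times\TT\to\PP$ is a homeomorphism (Thurston), and each $\gr_\lambda$ is a real analytic diffeomorphism of $\TT$ \cite{ScW,Du09}. With a suitable sign convention, $t+iy\mapsto\Gr_{y\lambda}\tw_{t\lambda}Y$ is holomorphic for $y>0$ and continuous for $y\geq0$ \cite{Mc98}.
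\item[(F3)] We have $\Ext_\lambda(\gr_\lambda Y)=\ell_\lambda(Y)+O(1)$, with a constant depending only on $g$ \cite{Ta}.
\item[(F4)] Fix $X$, and put $\phi_X(\lambda)=\Gr_\lambda(\gr_\lambda^{-1}X)\in Q(X)$. Then $\phi_X:\ML\to Q(X)$ is a homeomorphism, and by \cite[Theorem 1.1]{Du07},
\[\|2\phi_X(\lambda)+q_X(\lambda)\|\leq C(X)\bigl(1+\|q_X(\lambda)\|^{1/2}\bigr).\]
\item[(F5)] Consider a nonempty closed subset of a stratum of quadratic differentials, invariant under the upper triangular subgroup of $\operatorname{GL}_2^+(\RR)$. It is a finite union of affine invariant submanifolds \cite{EMM}. These are locally finite unions of complex linear subspaces in period coordinates, and they are algebraic \cite{Fi}. The set contains a horizontally periodic differential \cite{SmW}.
\end{itemize}

\subsection{Simultaneous Uniformization}
For $X,Y\in\TT$, let $\sigma(X,Y)\in\PP$ be the projective structure on $X$ given by the quasi-Fuchsian group which uniformizes $X$ and $\overline{Y}$. It is holomorphic in $X$ and antiholomorphic in $Y$. The \emph{Bers embedding}
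\[\beta_X(Y)=\sigma(X,Y)-\sigma(X,X)\in Q(X)\]
is an antiholomorphic open embedding. By Nehari's theorem, $\|\beta_X(Y)\|$ is bounded in terms of $g$. The coordinates given by $\overline{\beta_X}$ are geodesic at $X$ for the Weil-Petersson metric \cite{Ah}.

For $a\in T_X\TT$ and $b\in T_Y\TT$, put
\[\Omega_{X,Y}(a,b)=\langle d\beta_X(b),a\rangle.\]
This pairing is nondegenerate, holomorphic in $X$ and antiholomorphic in $Y$. On the diagonal it is a real multiple of the Weil-Petersson Hermitian form \cite{Ah,Mc00a}. A function which is holomorphic in $X$ and antiholomorphic in $Y$ is determined by its values on the diagonal. Hence $\Omega_{X,Y}(a,b)=\overline{\Omega_{Y,X}(b,a)}$. In the same way, the K\"ahler condition shows that $\sigma(\cdot,Y)-\sigma(\cdot,Y')$ is a \emph{closed} holomorphic 1-form on $\TT$, for any $Y$ and $Y'$.

For $X\in N_\reg$, let $\nu_X$ be the Weil-Petersson orthogonal complement of $T_XN$. Let $U_X,C_X\suq Q(X)$ be the annihilators of $\nu_X$ and $T_XN$ respectively.

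\begin{proposition}\label{propn:linear}
Suppose that $V$ is totally geodesic. Then $N$ is smooth, and the orthogonal projection $\Pi$ onto $TN$ is holomorphic along $N$. For $X,Y\in N$, the set $\beta_Y(N)$ is open in $U_Y$, and $d\beta_Y(\nu_X)=C_Y$.

Conversely, if $\beta_X(N)$ lies in a linear subspace of dimension $d$ for every $X\in N^\circ$, then $V$ is totally geodesic.
\end{proposition}
\begin{proof}
If $V$ is totally geodesic, then $\Pi$ is parallel along $N_\reg$, hence holomorphic. So the pairing $\Omega_{X,Y}$ of a normal vector with a tangent vector vanishes on $N_\reg\times N_\reg$, since it vanishes on the diagonal. This gives $\beta_Y(N)\suq U_Y$ and $d\beta_Y(\nu_X)=C_Y$. As $\dim U_Y=d$, the set $\beta_Y(N)$ is a component of $U_Y\cap\beta_Y(\TT)$, and in particular $N$ is smooth. The converse holds because Bers coordinates are geodesic at their centre.
\end{proof}

\section{Special Subvarieties}\label{sect:special}
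Let $\EE\suq\ML$ be the set of laminations whose earthquake flow preserves $N$. It is a closed $G$-invariant cone. By (F1) and \ref{lma:flow}, a lamination $\lambda$ belongs to $\EE$ exactly when the gradient $\nabla\ell_\lambda$ is tangent to $N_\reg$. Throughout this section we assume that $V$ is special, so that $\EE\neq\{0\}$.

\subsection{Teichm\"uller Discs}
\begin{lemma}\label{lma:discs}
If $0\neq\lambda\in\EE$, then $\gr_\lambda(N)=N$, and for each $X\in N$ the Teichm\"uller disc of $q_X(\lambda)$ lies in $N$.
\end{lemma}
\begin{proof}
Since $\TT$ is Stein, $N$ is cut out by global holomorphic functions. For $Y\in N$, the map $t+iy\mapsto\gr_{y\lambda}\tw_{t\lambda}Y$ sends the real axis into $N$, so by (F2) it sends the upper half plane into $N$. Thus $\gr_\lambda(N)\suq N$. The real analytic map $\gr_\lambda^{-1}$ then sends a nonempty open subset of $N_\reg$ into $N$, and equality follows by continuation.

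Now put $Y_r=\gr_{r\lambda}^{-1}X\in N$ and $f_r(t+iy)=\gr_{yr\lambda}\tw_{tr\lambda}Y_r$. These are holomorphic maps into $N$ with $f_r(i)=X$, so some sequence of them with $r\to\infty$ converges to a holomorphic map $f$. By (F3),
\[y^2r^2\Ext_\lambda(f_r(iy))=yr\,\ell_\lambda(Y_r)+O(1).\]
Comparing this with the case $y=1$ gives $\Ext_\lambda(f(iy))=\Ext_\lambda(X)/y$.

The Teichm\"uller distance from $f(iy)$ to $f(iy')$ is at most $\frac12|\log(y/y')|$. By Gardiner's formula \cite{Ga}, the differential of $\frac12\log\Ext_\lambda$ at $X$ is, up to sign, the real part of $q_X(\lambda)/\|q_X(\lambda)\|$, and so has norm 1. It follows that $y\mapsto f(iy)$ is the Teichm\"uller geodesic of $q_X(\lambda)$. The analytic set $N$ contains this geodesic, and hence the whole disc.
\end{proof}

Let $D_X\suq Q(X)$ consist of $0$ and the differentials whose Teichm\"uller disc lies in $N$. For Teichm\"uller totally geodesic submanifolds, the linearity in the next statement is due to Benirschke and Serv\'an \cite{BS}.

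\begin{proposition}\label{propn:cone}
Let $\EE'\neq\{0\}$ be a closed $G$-invariant subcone of $\EE$, and let $X\in N^\circ$. Then $q_X(\EE')=D_X$, and this is a complex linear space of dimension $d$. In particular $\EE'=\EE$, and $\EE$ is homeomorphic to $\RR^{2d}$.
\end{proposition}
\begin{proof}
The set $\{q_Y(\lambda):Y\in N,\ 0\neq\lambda\in\EE'\}$ is closed among nonzero differentials and is $G$-invariant. So its image $\mathcal{A}$ over $\MM_g$ is closed. Upper triangular matrices only rescale the horizontal foliation, so by \ref{lma:discs} they preserve $\mathcal{A}$. By (F5), $\mathcal{A}$ is algebraic.

Fix $0\neq\lambda\in\EE'$. On a differential with horizontal foliation $\lambda$, the height of a saddle connection is a distance between branch points of the dual tree of $\lambda$. So the imaginary parts of its periods take only countably many values. By Baire's theorem, there is a nonempty open set of $Y\in N_\reg$ for which $q_Y(\lambda)$ lies in one linear chart of one affine invariant submanifold of $\mathcal{A}$, with constant imaginary parts. The real parts then embed an open subset of $\RR^{2d}$. Hence this submanifold has complex dimension at least $2d$, and it dominates $V$. The projectivization of $\mathcal{A}$ is proper over $V$, so every fibre of $\mathcal{A}$ has dimension at least $d$. Since $X\in N^\circ$, this says that $q_X(\EE')$ is an algebraic cone of dimension at least $d$. It lies in $D_X$.

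Next, restriction $D_X\to T_X^*N$ is injective. Indeed, suppose that $q\neq0$ and $q'$ have the same restriction. Pairing with $\bar q/|q|\in T_XN$ gives $\int q'\bar q/|q|=\|q\|$, so $\|q'\|\geq\|q\|$. By symmetry the norms are equal, which forces $q'=q$.

Thus restriction is a finite injective morphism from the cone $q_X(\EE')$ to $T_X^*N\cong\CC^d$. It is therefore bijective, and $q_X(\EE')=D_X$. The inverse is holomorphic and homogeneous of degree one, hence linear.
\end{proof}

\begin{corollary}\label{cor:convex}
For each $Y\in N$, the map $\lambda\mapsto\tw_\lambda Y$ is a homeomorphism $\EE\to N$.
\end{corollary}
\begin{proof}
By (F1) and \ref{propn:cone}, its image is a closed topological $2d$-manifold in $N$. Apply \ref{lma:top}.
\end{proof}

\subsection{Algebraic Twists}
The deformation of cylinders in the next proof follows Wright \cite{Wr15}.

\begin{lemma}\label{lma:integral}
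The cone $\EE$ contains a nonzero multicurve with integer weights.
\end{lemma}
\begin{proof}
Take $\EE'=\EE$ in the proof of \ref{propn:cone}. By (F5), $\mathcal{A}$ contains a horizontally periodic differential, so $\EE$ contains a weighted multicurve. Choose one, $\lambda=\sum h_j\alpha_j$, with minimal support. Every element of $\EE$ supported on the $\alpha_j$ is a multiple of $\lambda$. Otherwise, tangency being a linear condition on the weights, we could subtract a multiple of it from $\lambda$ and shrink the support.

Let $X\in N^\circ$. The cylinders of $q=q_X(\lambda)$ have heights $h_j$, circumferences $c_j$ and moduli $m_j=h_j/c_j$. Let $R$ be the smallest rational subspace containing $(m_j)$. By Kronecker's theorem, the closure of the horocycle orbit of $q$ contains the differential obtained by twisting the cylinders through distances $v_jc_j$, for every $v\in R$. By complex linearity, $\mathcal{A}$ also contains the differentials with heights $h_j+v_jc_j$, for small $v\in R$. As $X\in N^\circ$, their horizontal foliations lie in $\EE$. Hence $\dim R=1$, and $(m_j)$ is proportional to a vector $(a_j)$ of positive integers.

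The multitwist with exponents $a_j$ therefore preserves the Teichm\"uller disc of $q$. For $Y$ in this disc, the earthquake of $Y$ along $\sum a_j\ell_{\alpha_j}(Y)\alpha_j$ is the image of $Y$ under this multitwist or its inverse. So it lies in $N$. By \ref{cor:convex} and (F1), this lamination lies in $\EE$. Thus $(a_j\ell_{\alpha_j}(Y))$ is proportional to $(h_j)$.

Finally, move $Y$ along the ray on which the cylinders have moduli $ym_j$. As $y\to\infty$ we have $\ell_{\alpha_j}(Y)\sim\pi/(ym_j)$, by the usual asymptotics for plumbing \cite{Wo90}. So all the $h_j$ are equal.
\end{proof}

\begin{proposition}\label{propn:specialAlg}
A special subvariety is bi-algebraic.
\end{proposition}
\begin{proof}
By \ref{lma:integral} and \ref{propn:cone}, the multiples of integral multicurves in $\EE$ are dense in $\EE$. Let $X\in N_\reg$. Infinitesimal earthquakes give a continuous injection of $\EE\cong\RR^{2d}$ into $T_XN$, so they span it over $\RR$. We can thus choose integral multicurves $\lambda_1,\dots,\lambda_{2d}\in\EE$ such that
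\[(t_1,\dots,t_{2d})\mapsto\tw_{t_1\lambda_1}\cdots\tw_{t_{2d}\lambda_{2d}}X\]
parametrises a neighbourhood of $X$ in $N$.

A twist through distance $t$ along a curve $\alpha$ modifies a representation $\rho$ by matrices which have the same eigenvectors as $\rho(\alpha)$, and eigenvalues $e^{\pm t/2}$. So on this neighbourhood all traces are algebraic functions of $e^{t_1},\dots,e^{t_{2d}}$. Their algebraic relations hold on all of $N$ by continuation.
\end{proof}

\subsection{Linear Bers Slices}
\begin{proposition}\label{propn:specialGeo}
A special subvariety is totally geodesic.
\end{proposition}
\begin{proof}
By (F2), \ref{propn:cone} and \ref{cor:convex}, the set
\[\mathcal{Z}=\{\Gr_\lambda Y:\lambda\in\EE,\ Y\in N\}\]
is a closed topological $4d$-manifold in $\PP$. The holonomy of $\Gr_{y\lambda}\tw_{t\lambda}Y$ is holomorphic in $t+iy$ and lies in $W$ when $y=0$. So $\mathcal{Z}\suq\hol^{-1}(W)$, which has pure dimension $2d$ by \ref{propn:specialAlg}. By \ref{lma:top}, $\mathcal{Z}$ is a complex analytic set.

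Let $X\in N^\circ$ and $Z=\mathcal{Z}\cap Q(X)$. By \ref{lma:discs} we have $Z=\phi_X(\EE)$, so $Z$ is an analytic set homeomorphic to $\RR^{2d}$. It has pure dimension $d$, and $Z_\reg$ is connected because its complement has real codimension at least two in a manifold.

Choose a linear projection $p:Q(X)\to D_X$. By (F4), the map $p\circ\phi_X\circ q_X^{-1}$ of $D_X$ differs from $-\frac12\mathrm{id}$ by $O(1+\|q\|^{1/2})$. It is therefore proper of degree one. So $p:Z\to D_X$ is a finite branched covering with one sheet, and $Z$ is the graph of an entire map $D_X\to\ker p$. By (F4) again, this map is $O(1+\|q\|^{1/2})$, hence constant. Since $0\in Z$, we get $Z=D_X$.

The analytic set $\mathcal{Z}$ contains $\sigma(Y,Y)$ for all $Y\in N$, so it contains $\sigma(N\times N)$. Thus $\beta_X(N)\suq D_X$, and \ref{propn:linear} applies.
\end{proof}

\section{Totally Geodesic Subvarieties}\label{sect:geodesic}
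\begin{theorem}\label{thm:key}
Every totally geodesic subvariety of $\MM_g$ is special.
\end{theorem}
We first show that such a subvariety has a cusp, and choose coordinates there. Lemmas \ref{lma:annulus} and \ref{lma:small} give the exponentially small normal derivative. Lemma \ref{lma:jacobian} shows that the Bers embedding contracts at a slower rate. The theorem follows by comparing the two.

\subsection{Existence of a Cusp}
Weil-Petersson and Teichm\"uller total geodesy are compared in \cite{HZ,P2}, and I do not claim the next statement as new. We give a direct proof.

\begin{proposition}\label{propn:noncompact}
A totally geodesic subvariety is not compact.
\end{proposition}
\begin{proof}
Suppose that $V$ is compact. The transpose $\Pi^*:Q(X)\to U_X$ is a projection with kernel $C_X$, and it is holomorphic and $G$-equivariant along $N$. Its operator norm attains a maximum $R\geq1$. Choose $X\in N$ and $q\in Q(X)$ with $\|q\|=1$ and $\|\Pi^*q\|=R$.

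By dominated convergence, the norm is $C^1$ on the cotangent bundle away from the zero section. Since $q$ minimises the norm on $q+C_X$, the vector $v$ represented by $\mu_0=\bar q/|q|$ annihilates $C_X$. So $v\in T_XN$.

Write $q=d\zeta^2$ locally. Along the Teichm\"uller disc with Beltrami coefficients $z\mu_0$, the differentials $(d\zeta+z\,d\bar\zeta)^2$ vary holomorphically and have norm $1-|z|^2$. Choose a holomorphic germ $(X_z,q_z)$ with the same 1-jet at $z=0$ and with $X_z\in N$. Then $\|q_z\|=1-|z|^2+\Ree(cz^2)+o(|z|^2)$ for some $c$. Writing $M_r$ for the mean over $|z|=r$, we get
\begin{equation}\label{eqn:upper}
M_r\|q_z\|=1-r^2+o(r^2).
\end{equation}

Put $p_z=\Pi^*q_z$, and let $\mu$ be any bounded Beltrami differential representing $v$. The map from Beltrami coefficients on $X$ to $\TT$ is a holomorphic submersion, so $X_z$ lifts to a holomorphic family $\mu(z)=z\mu+O(z^2)$. Apply the derivative of this submersion at $\mu(z)$ to $\bar p_0/|p_0|$. The result is a holomorphic vector field along $X_z$, represented by a Beltrami differential whose modulus, pulled back to $X$, is $1/(1-|\mu(z)|^2)$. Its pairing with $p_z$ is a holomorphic function $k(z)$ with $k(0)=R$. The pullback of $|p_z|$ tends to $|p_0|$ in $L^1$, so
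\[|k(z)|\leq\|p_z\|+|z|^2\int|\mu|^2|p_0|+o(|z|^2).\]
Averaging gives
\begin{equation}\label{eqn:lower}
M_r\|p_z\|\geq R-r^2\int|\mu|^2|p_0|-o(r^2).
\end{equation}

Since $\|p_z\|\leq R\|q_z\|$, we conclude that $\int|\mu|^2|p_0|\geq R$ for every representative $\mu$ of $v$. Equality holds for $\mu_0$. Taking the first variation, $\bar\mu_0|p_0|=q|p_0|/|q|$ annihilates all infinitesimally trivial Beltrami differentials, so it belongs to $Q(X)$. Hence $|p_0|/|q|$ is constant, and $p_0$ is a multiple of $q$. As $\Pi^*$ is a projection, $p_0=q$ and $R=1$.

We may therefore run the argument for any $X\in N$ and any unit vector $q\in U_X$. With $\mu=\mu_0$, (\ref{eqn:upper}) and (\ref{eqn:lower}) give $M_r(\|q_z\|-\|p_z\|)=o(r^2)$. Write $q_z-p_z=\varphi_z=z\varphi+O(z^2)$. Since $p_z$ minimises the norm on $p_z+C_{X_z}$,
\[\|q_z\|-\|p_z\|=\int\Bigl(|p_z+\varphi_z|-|p_z|-\Ree\frac{\varphi_z\bar p_z}{|p_z|}\Bigr).\]
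The integrand is nonnegative. Dividing by $r^2$, averaging and applying Fatou's lemma, we find $\frac14\int|\varphi|^2/|q|\leq0$. So $\varphi=0$.

This says that the Teichm\"uller flow is tangent to the bundle $\bigcup_{X\in N}U_X$. A nonempty open subset of that bundle lies in a single stratum, where the flow is real analytic. So $N$ contains a Teichm\"uller segment, and hence a Teichm\"uller disc. But every quadratic differential has a cylinder \cite{Ma86}, so every Teichm\"uller disc is unbounded in $\MM_g$. This contradicts compactness.
\end{proof}

\subsection{Coordinates at a Cusp}\label{sect:cusp}
In this subsection $V$ is any noncompact subvariety. Its boundary in $\overline{\MM}_g$ has pure dimension $d-1$. Take a general point of a boundary component, at which curves $\alpha_1,\dots,\alpha_k$ are pinched. Take plumbing coordinates $(s,t_1,\dots,t_k)$ there, and write $t_j=e^{2\pi iw_j}$. Then $(s,w)$ are holomorphic coordinates on $\TT$, for $s$ small and all $\Imm w_j$ large. We need three of their standard properties \cite{Ma76,Wo90,Wo10}.
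\begin{itemize}
\item The Dehn twist about $\alpha_j$ acts by $w_j\mapsto w_j+1$.
\item The surface contains an annulus $A_j=\{0<\Imm x<\Imm w_j\}/\mathbb{Z}$ with core $\alpha_j$. If a quadratic differential equals $\varphi(x)\,dx^2$ on $A_j$, its pairing with $\partial/\partial w_j$ is a fixed nonzero multiple of the constant Fourier coefficient of $\varphi$.
\item The Weil-Petersson metric is comparable to $|ds|^2+\sum|dw_j|^2/(\Imm w_j)^3$.
\end{itemize}

The normalization of the closure of $V$ is smooth over our general point. So, after translating the marking, there is a holomorphic map
\[h:\Delta^{d-1}\times\{\Imm z>T_0\}\to N\]
for which $s$ and each $w_j-a_jz$ are holomorphic functions of $y\in\Delta^{d-1}$ and $e^{2\pi iz}$, including where $e^{2\pi iz}=0$. Here the $a_j$ are positive integers, and on $e^{2\pi iz}=0$ the map $y\mapsto s$ is an immersion. We have $h(y,z+1)=\tau h(y,z)$, where $\tau$ is the multitwist with exponents $a_j$. The image of $h$ has interior in $N$, so $\tau\in G$.

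\bigskip\noindent
\textbf{Notation:} We write $T=\Imm z$ and $u=\sum a_j\,\partial/\partial w_j$, so that $\partial h/\partial z=u+O(e^{-2\pi T})$. Vectors and matrices are measured in the Euclidean norm of the coordinates $(s,w)$. We shrink $\Delta$ and increase $T_0$ when necessary. In particular, each point $h(y,z)$ is the centre of a coordinate polydisc of fixed radius, on which the coordinate vectors have bounded Teichm\"uller norm.

\subsection{Estimates at a Cusp}
Let $L_j(X,Y)$ be the complex length of $\alpha_j$ in the holonomy of $\sigma(X,Y)$, normalised so that $L_j(X,X)=\ell_{\alpha_j}(X)$. It is holomorphic in $X$, and $L_j(Y,X)=\overline{L_j(X,Y)}$. Put
\[H(X,Y)=\sum_ja_jL_j(X,Y)^2.\]
Let $\Lambda$ be the holomorphic function, on a small disc about $4$, with $\Lambda(4\cosh^2(L/2))=L^2$ for small $L$.

\begin{lemma}\label{lma:annulus}
Let $X=(s,w)$ with $\eta=\Imm w_j$ large, and let $Y\in\TT$ be arbitrary. Let $\varphi(x)$ be the Schwarzian derivative of the developing map of $\sigma(X,Y)$ on $A_j$, and let $P_j(X,Y)$ be its constant Fourier coefficient. Then, uniformly in $Y$,
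\[L_j(X,Y)^2=\Lambda(\tr^2\alpha_j)=-2P_j(X,Y)+O(e^{-\pi\eta}),\qquad L_j(X,Y)=O(1/\eta).\]
\end{lemma}
\begin{proof}
The developing map is univalent on the strip $0<\Imm x<\eta$. By Nehari's theorem, $|\varphi|\leq6/r^2$ at distance $r$ from the boundary. So $P_j=O(\eta^{-2})$. Estimating the other Fourier coefficients on $\Imm x=1$ and $\Imm x=\eta-1$ gives $\varphi=P_j+O(e^{-\pi\eta})$ on the middle line.

Integrate $f''+\frac12\varphi f=0$ over one period of that line. Comparing with the equation in which $\varphi$ is replaced by $P_j$, we get
\[\tr^2\alpha_j=4\cosh^2\sqrt{-P_j/2}+O(e^{-\pi\eta}).\]
Thus $L_j(X,Y)$ is close to $2\pi i\mathbb{Z}$ for every $Y$. It is continuous in $Y$ and real at $Y=X$, so it is close to $0$. Now apply $\Lambda$.
\end{proof}

\begin{lemma}\label{lma:small}
Suppose that $V$ is totally geodesic. For $X=h(y,z)$ and any $Y\in N$,
\[d_XH(X,Y)\circ(1-\Pi)=O(e^{-\pi T}).\]
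\end{lemma}
\begin{proof}
Let $Y'\in N$ and $\theta=\sigma(\cdot,Y)-\sigma(\cdot,Y')$. This is a closed holomorphic 1-form. On the polydisc about $X$, its coefficients are bounded independently of $X$, $Y$ and $Y'$. By \ref{lma:annulus} and the formula for the pairing with $\partial/\partial w_j$, on this polydisc we have
\[H(\cdot,Y)-H(\cdot,Y')=c\,\theta(u)+O(e^{-\pi T})\]
for an absolute constant $c$. The error is holomorphic, so Cauchy's estimate lets us differentiate. Since $\theta$ is closed and $u$ is constant, $d(\theta(u))=\partial_u\theta$. Hence, at $X$,
\begin{equation}\label{eqn:cartan}
d_XH(X,Y)-d_XH(X,Y')=c\,\partial_u\theta+O(e^{-\pi T})=c\,\partial_z\theta+O(e^{-\pi T}),
\end{equation}
where $\partial_z$ differentiates the coefficients along $h$.

By \ref{propn:linear}, the matrix of $\Pi$ along $h$ is holomorphic in $(y,z)$. It has period 1 in $z$. Being an orthogonal projection for the Weil-Petersson metric, it grows at most polynomially in $T$. So it extends holomorphically across $e^{2\pi iz}=0$. In particular $\Pi$ is bounded and $\partial_z\Pi=O(e^{-2\pi T})$.

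Also by \ref{propn:linear}, $\theta\circ(1-\Pi)=0$ along $N$. Differentiating gives
\[\partial_z\theta\circ(1-\Pi)=\theta\circ\partial_z\Pi=O(e^{-2\pi T}).\]
So the left side of (\ref{eqn:cartan}), composed with $1-\Pi$, is $O(e^{-\pi T})$ uniformly in $Y'$. Finally, let $Y'=h(0,iT')$ with $T'\to\infty$. By \ref{lma:annulus}, $H(\cdot,Y')=\overline{H(Y',\cdot)}$ tends to zero uniformly on $\TT$, so its derivative at $X$ tends to zero as well.
\end{proof}

\begin{lemma}\label{lma:jacobian}
Fix $Y=h(y_0,z_0)$, and let $B_T$ be a polydisc of small fixed radius about $(y_0,iT)$. Then $\|(d\beta_Y)^{-1}\|\leq e^{o(T)}$ uniformly on $h(B_T)$.
\end{lemma}
\begin{proof}
The matrix of $\Omega_{h(y,z),h(y_0,z')}$ is invertible, and it is bounded by the estimates of Nehari and Cauchy. So for a suitable constant $C$, the function
\[\psi(y,z,z')=C-\log\bigl|\det\Omega_{h(y,z),h(y_0,z')}\bigr|\]
is positive, pluriharmonic in $(y,z)$ and harmonic in $z'$. It is unchanged when 1 is added to both $z$ and $z'$. The estimate for the Weil-Petersson metric gives $\psi(y_0,iT,iT)=O(\log T)$.

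By the Herglotz representation in the variable $z$, the limit
\[\kappa(z')=\lim_{T\to\infty}\psi(y_0,x+iT,z')/T\]
exists and is independent of $x\in\RR$, and $\psi(y_0,z,z')\geq\kappa(z')(\Imm z-T_0)$. The function $\kappa$ is nonnegative and harmonic, with period 1. Taking $z=z'=iT$ shows that $\kappa(iT)\to0$. So $\kappa$ extends harmonically across $e^{2\pi iz'}=0$ with value zero there, and the minimum principle gives $\kappa=0$.

Thus $\psi(y_0,iT,z_0)=o(T)$. By Harnack's inequality, $\psi(y,z,z_0)=o(T)$ throughout $B_T$. Cramer's rule completes the proof.
\end{proof}

\subsection{Crossing the Bers Boundary}
\begin{proof}[\textbf{Proof of \ref{thm:key}}]
By \ref{propn:noncompact}, we may use the coordinates above. Fix $Y=h(y_0,z_0)$. Let $O\suq Q(Y)$ be the open set of projective structures for which every $\tr^2\alpha_j$ lies in the domain of $\Lambda$. The function
\[\widehat{H}=\sum_ja_j\Lambda(\tr^2\alpha_j)\]
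is holomorphic on all of $O$, whether or not the holonomy is discrete. For $X$ far into the cusp, \ref{lma:annulus} gives $\widehat{H}(\beta_Y(X))=\overline{H(X,Y)}$.

Fix $\varphi\in C_Y$, and consider the holomorphic function
\[F(q)=d\widehat{H}_q(\varphi),\qquad q\in O\cap U_Y.\]
For $X\in h(B_T)$, \ref{propn:linear} and \ref{lma:jacobian} give $\varphi=d\beta_Y(n)$, with $n\in\nu_X$ of norm at most $e^{o(T)}$. So by \ref{lma:small},
\begin{equation}\label{eqn:flat}
|F|\leq e^{-\pi T+o(T)}\quad\text{on }\beta_Y(h(B_T)).
\end{equation}

The derivative of $h$ at $(y_0,iT)$ converges to an injective linear map. So $\beta_Y\circ h:B_T\to U_Y$ is a uniformly bounded antiholomorphic map, whose derivative at the centre has an inverse of norm at most $e^{o(T)}$. By Cauchy's estimate and the inverse function theorem, its image contains a ball in $U_Y$ of radius $e^{-o(T)}$ about $q_T=\beta_Y(h(y_0,iT))$. Applying Cauchy's estimate to (\ref{eqn:flat}) on this ball, we see that every derivative of $F$ at $q_T$ tends to zero.

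The points $q_T$ are bounded, and $\tr^2\alpha_j\to4$ along them. So they accumulate at a point of $O\cap U_Y$. All derivatives of $F$ vanish there, so $F$ is zero near that point. This holds for every $\varphi\in C_Y$. Hence
\begin{equation}\label{eqn:normal}
d_XH(X,Y)|_{\nu_X}=0
\end{equation}
for $X$ in a nonempty open subset of $N$, and so for all $X\in N$. Since $Y$ was an arbitrary point in the image of $h$, (\ref{eqn:normal}) holds for all $Y\in N$ too. Setting $Y=X$, we conclude that the gradient of $\sum a_j\ell_{\alpha_j}^2$ is tangent to $N$.

It remains to produce a lamination. The monodromy of a non-isotrivial family over an algebraic curve is infinite and irreducible \cite{Sh,Mc00b}, so it contains a pseudo-Anosov class \cite{Iv}. Applying this to a curve through a general point of $V$, we find a pseudo-Anosov $f\in G$. Let $K$ be its stretch factor and $\lambda$ its attracting lamination, so that $K^{-n}f^n\alpha_j\to c_j\lambda$ with $c_j>0$. As $f$ is an isometry preserving $N$, the functions
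\[K^{-2n}\sum_ja_j\ell_{f^n\alpha_j}^2\]
all have gradient tangent to $N$. By (F1) they converge, with their derivatives, to $(\sum a_jc_j^2)\ell_\lambda^2$. The coefficient is positive, so $\nabla\ell_\lambda$ is tangent to $N$. Thus $\lambda\in\EE$.
\end{proof}

\section{Bi-Algebraic Subvarieties of \texorpdfstring{$\MM_g$}{Mg}}\label{sect:bialg}
One implication remains. As in the Shimura case \cite{UY}, we take the Zariski closure of an orbit of the monodromy group.

\begin{proposition}\label{propn:algSpecial}
A bi-algebraic subvariety is special.
\end{proposition}
\begin{proof}
The set $W_\reg\cap\TT$ is a real analytic manifold of dimension $2d$. So $N\cap W_\reg$ is a union of its components, and $N$, being the closure of that union, is semialgebraic.

Suppose that $G$ contains a multitwist $\tau$ about curves $\alpha_1,\dots,\alpha_k$, with nonzero exponents $a_j$. Let $R\suq\RR^k$ be the smallest rational subspace containing the vectors $(a_j\ell_{\alpha_j}(X))$ for all $X\in N$. We claim that, for every $c\in R$, the field which twists at rate $c_j$ about each $\alpha_j$ is tangent to $N$.

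By Baire's theorem, for a dense set of $X\in N$ the vector $(a_j\ell_{\alpha_j}(X))$ lies in no smaller rational subspace. After twisting such an $X$ through distances $t_j$, all traces are Laurent polynomials in the $e^{t_j/2}$. The points $\tau^nX\in W$ correspond to a cyclic subgroup of this torus, and its Zariski closure contains $(e^{c_j/2})$ for every $c\in R$. So the twist of $X$ by $c$ lies in $W$. This proves the claim on $N\cap W_\reg$, and \ref{lma:flow} shows that these twist flows preserve $N$.

If $V$ is not compact, then Section \ref{sect:cusp} provides such a $\tau$ with every $a_j>0$. Then $R$ contains a positive vector, and $V$ is special.

Suppose instead that $V$ is compact. Since $\TT$ is Stein, $N$ is not compact, so it contains a semialgebraic arc $X_r$ tending to infinity. The corresponding ideal point of $\mathcal{X}$ gives a multicurve such that all curves disjoint from it, including its own components, have bounded trace along the arc \cite{CS}. Extend it to a pants decomposition. The lengths of the pants curves are bounded above, and they are bounded below because $V$ is compact. So there are multitwists $\tau_r$ about these curves, tending to infinity, such that $\tau_r^{-1}X_r$ stays in a compact set. Only finitely many translates of $N$ meet that set. Hence $G$ contains a nontrivial multitwist, and the claim applies to it.

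Since $N$ is complex, the gradients $\xi_c=\sum c_j\nabla\ell_{\alpha_j}$, for $c\in R$, are tangent to $N_\reg$ too, and their local flows preserve $N$. The map $\ell=(\ell_{\alpha_j})$ sends $N$ into $R'=\{(c_j/a_j):c\in R\}$. At any $X\in N$, the linear map $c\mapsto d\ell(\xi_c)$ from $R$ to $R'$ is injective, because $c\cdot d\ell(\xi_c)=\|\xi_c\|^2$ and the $d\ell_{\alpha_j}$ are independent. So some $\xi_c$ has $d\ell(\xi_c)=-\ell(X)$, and $\sum\ell_{\alpha_j}$ has no minimum on $N$. But $N/G$ is compact, and only finitely many multicurves have length below a given bound somewhere on a given compact set. So the minimum is attained, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
An irreducible subvariety of $\MM_g$ of positive dimension is bi-algebraic if and only if it is totally geodesic, if and only if it is special.
\end{theorem}
\begin{proof}
A special subvariety has the other two properties by \ref{propn:specialAlg} and \ref{propn:specialGeo}. The converses are \ref{propn:algSpecial} and \ref{thm:key}.
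\end{proof}

\begin{corollary}
Let $V\suq\MM_g$ be a Weil-Petersson totally geodesic subvariety of dimension $d\geq1$, with lift $N$. Then $N$ contains the earthquake path between any two of its points. Moreover, there is an algebraic subvariety $W\suq\mathcal{X}$ of dimension $2d$ which contains the holonomy of every projective structure in the linear space $U_X$, for every $X\in N$.
\end{corollary}
\begin{proof}
The first statement follows from \ref{thm:main} and \ref{cor:convex}. For the second, $\hol^{-1}(W)$ contains $\sigma(X,X)$ for all $X\in N$, and hence contains $\sigma(N\times N)$. By \ref{propn:linear} it contains a nonempty open subset of each $U_X$, and so all of $U_X$.
\end{proof}

\end{document}
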